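\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\parag}[1]{\vspace{2mm}

\noindent{\bf #1} }

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\pts}{\mathcal P}
\newcommand{\td}{\operatorname{trdeg}}
\newcommand{\Var}{\operatorname{Var}}
\def\eps{{\varepsilon}}

\title{Linear and Near-Linear Bounds for Pinned $\ell_p$ Distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that, for every integer $p\ge 2$, every set of $n$ points in the plane contains a point with at least $ne^{-O_p(\sqrt{\log n})}$ distinct $\ell_p$ distances to the others. The previous bounds were $\Omega(n^{6/7-\eps})$ for $p\ge 3$, and $n^{1-o(1)}$ with no rate for $p=2$. We also prove the tight bound $\Omega(n)$ for all but countably many real $p>1$. Assuming Schanuel's conjecture, this bound holds for every irrational $p>1$.
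\end{abstract}

\section{Introduction}

In 1946, Erd\H os \cite{erd46} asked how few distances $n$ points in the plane can determine, and observed that a square grid determines only $O(n/\sqrt{\log n})$. Guth and Katz \cite{GK15} proved the nearly matching lower bound $\Omega(n/\log n)$.

In the \emph{pinned} version of the problem, all distances are measured from one point. For a finite $\pts\subset\RR^2$ and $u\in\pts$, let $D(u,\pts)$ be the number of distinct distances from $u$ to the other points of $\pts$. Sz\'ekely \cite{Szek97} showed that some $u$ satisfies $D(u,\pts)=\Omega(n^{4/5})$. The exponent was raised to $6/7$ by Solymosi and T\'oth \cite{SoTo01}, and later to $0.8641$ by Katz and Tardos \cite{KT04}. A recent preprint of OpenAI \cite{OAI26} proves that, for each fixed $\eps>0$, all but $o(n)$ of the points satisfy $D(u,\pts)\ge n^{1-\eps}$. That proof provides no rate.

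The same questions can be asked for any norm. Alon, Buci\'c, and Sauermann \cite{ABS} showed that, under a norm that is typical in the sense of Baire category, $n$ points determine at least $n-o(n)$ distances. This gives no information about a prescribed family of norms. Our subject is the family of $\ell_p$ metrics,
\[ \|a-b\|_p=\left(|a_x-b_x|^p+|a_y-b_y|^p\right)^{1/p},\qquad 1<p<\infty. \]
Under each of these, $n$ equally spaced points on a line determine $n-1$ distances, so no lower bound can be better than linear.

\parag{The sharp exponent for integer $p$.}
Garibaldi \cite{Garibaldi04} extended Sz\'ekely's bound to every $p>1$. A Polymath REU group, writing as Polly Matthews Jr.\ \cite{PM20}, improved this for integer $p$.

\begin{theorem}[\cite{PM20}] \label{th:Old}
Let $p\ge 2$ be an integer and let $\eps>0$. Under the $\ell_p$ metric, every set $\pts$ of $n$ points in $\RR^2$ contains a point $u$ with $D(u,\pts)=\Omega_{p,\eps}(n^{6/7-\eps})$.
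\end{theorem}

MacArthur and Sheffer \cite{MS26} recently obtained $\Omega(n^{6/7-\eps})$ distinct distances for a class of semi-algebraic norms, and $\Omega(n^{5/6})$ for every real $p>1$. As far as we know, the exponent $6/7$ has not been passed for any $p\ne2$, even without a pin. We replace it with the optimal exponent~$1$.

\begin{theorem} \label{th:Integer}
For every integer $p\ge2$ there exist $C,\alpha>0$ with the following property. Under the $\ell_p$ metric, every set $\pts$ of $n\ge2$ points in $\RR^2$ contains a point $u$ with
\[ D(u,\pts)\ge ne^{-C\sqrt{\log n}}. \]
Moreover, for every $k\ge1$, at most $nk^{-\alpha}e^{C\sqrt{\log n}}$ points $u\in\pts$ satisfy $D(u,\pts)\le n/k$.
\end{theorem}

For $p=2$, this makes the pinned bound of \cite{OAI26} quantitative, and reduces the number of points with fewer than $n^{1-\eps}$ distances from $o(n)$ to $n^{1-\alpha\eps+o(1)}$. Theorem \ref{th:Integer} is a consequence of a moment bound for binary forms.

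\begin{theorem} \label{th:Forms}
Let $F\in\Qb[x,y]$ be homogeneous of degree $p\ge2$ and not a power of a linear form. Then there exist $C,\alpha>0$ such that every set $\pts$ of $n\ge2$ points in $\CC^2$ satisfies
\[ \sum_{a\in\pts}\ \sum_{r\neq0}\big|\{b\in\pts\ :\ F(b-a)=r\}\big|^{1+\alpha}\le n^2e^{C\sqrt{\log n}}. \]
\end{theorem}

Theorem \ref{th:Old} was proved with crossing numbers. We build instead on the arithmetic method of \cite{OAI26}, from which we take the following ideas: moving to a number field, forming nested partitions at all of its places, replacing a giant part by its complement, turning the product formula into an additive identity, eliminating small cells by extremality, and deducing a variance bound. That work also relies on a feature special to $p=2$: a circle is the graph of a M\"obius map between two complex coordinates. Three ingredients are new here.
\begin{itemize}[noitemsep,topsep=1pt,leftmargin=5mm]
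\item We extremize a bipartite fractional moment. This handles sparse sets of pairs and yields the rate.
\item We control cells that contain little of a circle, for any number of linear factors.
\item We end with a single argument about heights, in place of the two limiting cases of \cite{OAI26}.
\end{itemize}

\parag{A linear bound for almost every $p$.}
MacArthur and Sheffer \cite{MS26} asked for the minimum number of distinct $\ell_p$ distances for any one finite $p>1$. We show that it is $\Theta(n)$ for all but countably many $p$, even with a pin.

\begin{theorem} \label{th:Generic}
There exists an absolute constant $c>0$ for which the following holds. \\[2mm]
(a) For all but countably many real $p>1$, under the $\ell_p$ metric, every set $\pts$ of $n\ge2$ points in $\RR^2$ contains a point $u$ with $D(u,\pts)\ge cn$. \\[2mm]
(b) If Schanuel's conjecture is true, then the same holds for every irrational $p>1$.
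\end{theorem}

The proof is independent of the proof of Theorem \ref{th:Forms}. It combines a transcendence theorem of Bays, Kirby, and Wilkie \cite{BKW10} with a bound for unit equations. Such bounds were applied to Euclidean unit distances by Schwartz \cite{Schwartz}, and functional transcendence was applied to sums of irrational powers by Harrison \cite{Harrison}.

It is natural to expect a linear bound for every $p\in(1,\infty)$ other than $2$. We do not prove this. For integer $p\ge 3$ a factor of $e^{C\sqrt{\log n}}$ remains. For non-integer rational $p$, and for a countable set of irrational $p$, we have no new unconditional bound.

Section \ref{sec:Integer} contains the proofs of Theorems \ref{th:Integer} and \ref{th:Forms}. Section \ref{sec:Generic} contains the proof of Theorem \ref{th:Generic}.

\section{$\ell_p$ metrics with integer $p$} \label{sec:Integer}

In this section we fix a form $F$ as in Theorem \ref{th:Forms}, and all constants may depend on it. We write $F=L_1\cdots L_p$, where the $L_j$ are linear forms over $\Qb$ that are not all proportional. We begin with the tools that the proof requires.

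\parag{Level curves.}
A \emph{level curve} centered at $a$ is a set $\{z: F(z-a)=r\}$ with $r\ne0$. A line is \emph{special} if some $L_j$ is constant on it.

\begin{lemma} \label{le:Curves}
(a) A special line meets a level curve in at most $p$ points. \\[2mm]
(b) Let $\gamma\subset\Qb^2$ be an irreducible curve of degree at most $d$. There are $O_d(1)$ points $c$ for which $F(c-z)$ is a nonzero constant on $\gamma$. If $g$ is a polynomial of degree at most $p$ that is not identically zero on $\gamma$, then there are $O_d(1)$ points $c$ for which $F(c-z)=g(z)$ on $\gamma$.
\end{lemma}
\begin{proof}
Consider a line $z=z_0+tz_1$ with $L_j(z_1)=0$, and choose $i$ with $L_i(z_1)\neq0$. As a polynomial in $t$, the function $F(c-z)$ is zero or non-constant. In the latter case, its roots leave at most $p$ options for $L_i(c)$. Its leading coefficient is a fixed multiple of a positive power of $L_j(c-z_0)$, which leaves at most $p$ options for $L_j(c)$. This proves (a), and also (b) for special lines.

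On any other $\gamma$, each $L_j$ attains all but at most $d$ values. If the value $L_j(c)$ is attained at $z\in\gamma$, then $F(c-z)=0$. A nonzero constant has no zeros, and $g$ has at most $pd$ zeros on $\gamma$ by B\'ezout's theorem. Either way, there are $O_d(1)$ options for each $L_j(c)$.
\end{proof}

\parag{Heights.}
For the following facts, see \cite[Chapter 1]{BG06}. Let $K$ be a number field. For each place $v$ of $K$, let $|\cdot|_v$ extend one of the standard absolute values of $\QQ$, and set $w_v=[K_v:\QQ_v]/[K:\QQ]$. The weights of the archimedean places sum to one. Every $z\in K^*$ satisfies the \emph{product formula} $\sum_v w_v\log|z|_v=0$, and its \emph{height} is
\[ h(z)=\frac12\sum_v w_v\big|\log|z|_v\big|. \]
The height does not depend on $K$. If $\chi$ is a root of a nonzero polynomial whose coefficients are fixed polynomials in $z_1,\ldots,z_m$, then $h(\chi)=O(1+\sum h(z_i))$. We also need a theorem of Zhang \cite{Zhang95} (see also \cite[Chapter 4]{BG06}).

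\begin{theorem} \label{th:Zhang}
Let $V\subset(\Qb^*)^m$ be an irreducible variety that is not a translate of a subtorus by a torsion point. Then there exists $c>0$ such that the points of $V$ with $\sum h(z_i)\le c$ are not Zariski dense in $V$.
\end{theorem}

Given points $a_1,b_1,a_2,b_2,\ldots$ and a choice of $u_i\in\{a_i,b_i\}$ for $1\le i\le4$, we set
\[ \rho_{il}=\frac{F(b_l-a_i)}{F(b_1-a_i)}\qquad\text{and}\qquad \chi_j=\frac{L_j(u_1-u_2)\,L_j(u_3-u_4)}{L_j(u_1-u_3)\,L_j(u_2-u_4)}. \]

\begin{lemma} \label{le:Rigid}
There exist $N\ge6$ and a nonzero polynomial $G$ over $\Qb$ with the following property. If $a_1,b_1,\ldots,a_N,b_N\in\Qb^2$ satisfy $G(a_1,\ldots,b_N)\ne0$, then each $L_j$ takes $2N$ distinct values at these points, and for every choice of $u_1,\ldots,u_4$,
\[ 1+\sum_{j=1}^p h(\chi_j)=O\Big(\sum_{i,l\le N}h(\rho_{il})\Big). \]
\end{lemma}
\begin{proof}
First let $(a_i)$ and $(b_l)$ be infinite sequences of points whose coordinates are independent variables. Let $M$ be the algebraic closure of the field generated by these variables. We claim that each $\chi_j$ is algebraic over the field generated by $\Qb$ and the $\rho_{il}$. It suffices to show that every automorphism $\sigma$ of $M$ that fixes this field takes $\chi_j$ to one of $\chi_1,\ldots,\chi_p$.

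Write $u'=\sigma(u)$. There exist $t_i\in M^*$ such that $F(b'_l-a'_i)=t_iF(b_l-a_i)$ for all $i,l$. The points $a'_i$ are Zariski dense in $M^2$. Hence the span of the polynomials $F(z-a'_i)$ contains all translates of $F$, and so all partial derivatives of $F$. Since $F$ is not a power of a linear form, its derivatives of order $p-1$ span all linear forms. We may thus write $z=\sum_i F(z-a'_i)c_i$ with finitely many $c_i\in M^2$. The polynomial map $\Xi(z)=\sum_i t_iF(z-a_i)c_i$ takes each $b_l$ to $b'_l$. As the $b_l$ are also Zariski dense, we have the polynomial identities
\[ \prod_{j=1}^p L_j(\Xi(z)-a'_i)=t_i\prod_{j=1}^pL_j(z-a_i). \]
No factor on the left is constant, since the values $L_j(b'_l)$ are distinct. Therefore, each has degree one, and $L_j(\Xi(z)-a'_i)=\lambda L_{j'}(z-a_i)$ for some $j'$ and $\lambda\ne0$. The linear part of the left side does not depend on $i$, so the same $j'$ and $\lambda$ serve for all $i$. Substituting $z=b_l$ and taking differences gives $L_j(u'-w')=\lambda L_{j'}(u-w)$ for any two of the points $u,w$. Thus $\sigma(\chi_j)=\chi_{j'}$, proving the claim.

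For each $j$ and each choice of $u_1,\ldots,u_4$, fix an equation for $\chi_j$ whose coefficients are polynomials in the $\rho_{il}$. Take $N\ge6$ so that only indices $i,l\le N$ appear. We let $G$ vanish when some $L_j$ repeats a value and when one of the leading coefficients vanishes. At all other algebraic tuples, $h(\chi_j)=O(1+\sum h(\rho_{il}))$.

It remains to bound $\sum h(\rho_{il})$ from below. The $N(N-1)$ functions $\rho_{il}$ with $l\ge2$ depend on $4N<N(N-1)$ variables, so the closure $V$ of their joint image is a proper irreducible subvariety of the torus. No nontrivial monomial in them is constant, since the factor $L_1(b_l-a_i)$ occurs only in $\rho_{il}$. By Theorem \ref{th:Zhang}, we have $\sum h(\rho_{il})>c$ outside a proper subvariety of $V$. We let $G$ vanish also on the preimage of this subvariety.
\end{proof}

With these tools in hand we turn to Theorem \ref{th:Forms}, whose statement we repeat.
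\vspace{2mm}

\noindent {\bf Theorem \ref{th:Forms}.}
\emph{Let $F\in\Qb[x,y]$ be homogeneous of degree $p\ge2$ and not a power of a linear form. Then there exist $C,\alpha>0$ such that every set $\pts$ of $n\ge2$ points in $\CC^2$ satisfies}
\[ \sum_{a\in\pts}\ \sum_{r\neq0}\big|\{b\in\pts\ :\ F(b-a)=r\}\big|^{1+\alpha}\le n^2e^{C\sqrt{\log n}}. \]

\begin{proof}
The distinctness of the points and the value of the sum are determined by finitely many polynomial equations and inequations over $\Qb$. By the Nullstellensatz, we may assume that $\pts\subset\Qb^2$.

Consider finite sets $A,B\subset\Qb^2$. A \emph{fiber} of $a\in A$ is a nonempty intersection of $B$ with a level curve centered at $a$. For $0<\eps\le\alpha<1$, we set
\[ T(A,B)=\sum_{a\in A}\ \sum_{\text{fibers }\Phi\text{ of }a}|\Phi|^{1+\alpha},\qquad U(A,B)=|A|^{1-\alpha}|B|^{1+\eps}\max\{|A|,|B|\}^\alpha. \]
It suffices to find one $\alpha$ such that $T(A,B)\le\alpha^{-3/\eps}U(A,B)$ for all $A,B$ and all $\eps\le\alpha$. The theorem then follows by taking $A=B=\pts$ and $\eps=\min\{\alpha,1/\sqrt{\log n}\}$.

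Assume that there is no such $\alpha$. Take a sequence $\alpha\to0$ and a counterexample $(\eps,A,B)$ for each term. The notation $o(\cdot)$ refers to this limit, and the constants in $O(\cdot)$ do not depend on the term. Set
\[ \delta=\alpha^{1/\eps}=o(1). \]
After passing to subsets, we may assume that $T(A',B')/U(A',B')$ is maximized over nonempty $A'\subseteq A$ and $B'\subseteq B$ by $(A,B)$. We write $T=T(A,B)$ and $U=U(A,B)$, so $T\ge\delta^{-3}U$. Our plan is to show that, for random points of $A$ and $B$, the heights $h(\rho_{il})$ are too small for Lemma \ref{le:Rigid}.

\parag{Consequences of extremality.}
Choose a point $a\in A$ and a fiber $\Phi$ of $a$ with probability $|\Phi|^{1+\alpha}/T$. Set $k=|\Phi|$, let $\mu$ be the uniform measure on $\Phi$, and choose $b,c$ independently from $\mu$. The symbols $\EE$ and $\Pr$ refer to this experiment, and $\EE_c$ averages over $c$ alone. Let $\pi$ be the distribution of $(a,b)$, and let $\pi_A,\pi_B$ be its marginals. A pair $(a,b)$ with $F(b-a)\neq0$ determines $k=k(a,b)$, and $\pi(a,b)=k^\alpha/T$. For other pairs we set $k(a,b)=0$.

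For $A'\subseteq A$ and $B'\subseteq B$ of relative sizes $x$ and $y$, maximality gives
\[ \EE\big[\one_{A'}(a)\mu(B')^{1+\alpha}\big]=T(A',B')/T\le x^{1-\alpha}y^{1+\eps}\max\{x,y\}^\alpha. \]
We apply this after deleting one point from $A$ or from $B$. The inequalities $(1-t)^{1-\alpha}\le1-(1-\alpha)t$ and $(1-t)^{1+\alpha}\ge1-(1+\alpha)t$ show that, pointwise,
\begin{equation} \label{eq:Degree}
\pi_A\ge(1-\alpha)/|A|\qquad\text{and}\qquad\pi_B\ge(1-\alpha)/|B|.
\end{equation}
Hence, now with $x=\pi_A(A')$ and $y=\pi_B(B')$,
\begin{equation} \label{eq:Extremal}
\begin{split}
\EE\big[\one_{A'}(a)\mu(B')^{1+\alpha}\big]&\le(1+o(1))\,x^{1-\alpha}y^{1+\eps}\max\{x,y\}^\alpha\\
&\le(1+o(1))(xy+\alpha y^2).
\end{split}
\end{equation}
Since $U\ge|A||B|$, every pair in the support of $\pi$ also satisfies
\begin{equation} \label{eq:SmallFiber}
\pi(a,b)/k(a,b)\le1/T=O(\delta^3)\,\pi_A(a)\pi_B(b).
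\end{equation}

Next, every curve $\gamma$ of degree $O(1)$ satisfies
\begin{equation} \label{eq:NoCurve}
\max_b\Pr[a\in\gamma\mid b]=O(\delta^3),\qquad\pi_A(\gamma)=O(\delta^3),\qquad\pi_B(\gamma)=O(\delta^3).
\end{equation}
To see this, assume that $\gamma$ is irreducible and fix $b$. If $F(b-z)$ vanishes on $\gamma$, then the first probability is zero. Otherwise, by Lemma \ref{le:Curves}(b) and B\'ezout's theorem, for all but $O(1)$ points $c$ the equation $F(c-z)=F(b-z)$ has $O(1)$ solutions $z\in\gamma$. Thus $\sum_{a\in A\cap\gamma}k(a,b)=O(|A|+|B|)$, and H\"older's inequality gives $\sum_{a\in A\cap\gamma}k(a,b)^\alpha=O(U/|B|)$. Dividing by $T\pi_B(b)$ proves the first bound, which implies the second. By the same lemma, for all but $O(1)$ centers $a$, each fiber has $O(1)$ points on $\gamma$. So $\pi_B(\gamma)=O(\delta^3+\EE[1/k])=O(\delta^3)$, by the second bound and \eqref{eq:SmallFiber}.

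Finally, $a$ and $b$ are nearly independent. Since $t\le t^{1+\alpha}+\alpha$ on $[0,1]$, we get from \eqref{eq:Extremal} that $\pi(A'\times B')\le xy+o(1)$. Replacing $B'$ by its complement gives $\pi(A'\times B')=xy+o(1)$, uniformly. Let $\EE'$ denote expectation under $\pi_A\times\pi_B$. Let $\mathcal R$ be the convex hull of the functions $\phi_1(a)\phi_2(b)$, where $\phi_1,\phi_2$ take values in $[-1,1]$. Then $\EE R-\EE'R=o(1)$ uniformly for $R\in\mathcal R$. The set $\mathcal R$ is closed under multiplication, and $|t|$ is a uniform limit of polynomials on $[-1,1]$. Therefore,
\begin{equation} \label{eq:Transfer}
\kappa:=\sup_{R\in\mathcal R}\big|\,\EE|R|-\EE'|R|\,\big|=o(1).
\end{equation}

\parag{Cells.}
This step follows \cite[Section 3]{OAI26}, with random lines in place of random grids. Let $K$ be a number field containing the coefficients of the $L_j$ and the coordinates of the points of $A\cup B$. For every place $v$, we define partitions of $K$ that are indexed by a \emph{level} $t\in\RR$ and become finer as $t$ grows.

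If $v$ is non-archimedean, then $z$ and $z'$ share a part when $|z-z'|_v\le e^{-t}$. If $v$ is archimedean, we embed $K$ in $\CC$ accordingly. We then let real lines in $\CC$ arrive in time as an isometry-invariant Poisson process, normalized so that a segment of length $r$ is crossed at rate $r$. The partition of level $t$ is cut out by the lines that arrive before time $e^t$. In both cases, distinct $z,z'$ share a part up to the level
\[ -\log|z-z'|_v+\xi(z,z'). \]
Here $\xi=0$ at non-archimedean places. At archimedean places, $e^\xi$ is exponentially distributed with mean one.

We write $\tau$ for a place together with an outcome of its process. For a quantity $X$ that depends on $\tau$, we obtain $\langle X\rangle$ by averaging over each process and summing over the places with weights $w_v$. In particular, $\langle\xi\rangle$, $\langle|\xi|\rangle$, and $\langle\xi^2\rangle$ are absolute constants.

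Set $\nu=(\pi_A+\pi_B)/2$. Given $\tau$, $j$, and $t$, pull the partition back to $A\cup B$ through $L_j$. A part is \emph{giant} if its $\nu$-measure exceeds $1/2$. The non-giant parts are the \emph{inner cells}. If there is a giant part, its complement is the \emph{outer cell}. Every cell $Q$ satisfies $\nu(Q)\le1/2$, and is labeled by its type and by $(\tau,j,t)$. For fixed $\tau$, the outer cells form $p$ chains under inclusion, and so do the inner cells that contain a given point.

For fixed $\tau$, we measure a family of cells by counting its members at level $t$ and integrating over $t$. Combining all places, we write
\[ \int\phi=\Big\langle\sum_{j=1}^p\int_\RR\ \sum_{\text{cells }Q\text{ of }(\tau,j,t)}\phi(Q)\,dt\Big\rangle. \]
Subscripts restrict the cells. For example, $\int_{v,\,\nu\ge\eta}$ includes only cells of the place $v$ with $\nu(Q)\ge\eta$.

For fixed $\tau$ and $j$, let $s_j(u,u')$ be the measure of the cells that contain $u$ and $u'$. Let $q_j(u)$ be the measure of the outer cells that contain $u$. By \eqref{eq:NoCurve}, a giant exists exactly up to some finite level $t_j$. Write $u\sim u'$ when the two points share a part. At a level with an outer cell $Q$, the number of cells that contain both points is $\one[u\sim u']-1+\one_Q(u)+\one_Q(u')$. At other levels it is $\one[u\sim u']$. Integrating, whenever $L_j(u)\ne L_j(u')$ we get
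\begin{equation} \label{eq:Local}
s_j(u,u')=q_j(u)+q_j(u')-t_j-\log|L_j(u-u')|_v+\xi(L_j(u),L_j(u')).
\end{equation}
All these terms have finite means and vanish at all but finitely many places. By the product formula, there exist functions $f_j$ such that
\begin{equation} \label{eq:Additive}
\langle s_j(u,u')\rangle=f_j(u)+f_j(u')\qquad\text{whenever }L_j(u)\ne L_j(u').
\end{equation}
We compare all errors with the quantity
\[ W=1+\sum_{j=1}^p\sum_u\nu(u)|f_j(u)|. \]

\parag{Four random pairs.}
If a cell $Q$ comes from $L_j$, then a \emph{$Q$-line} is a line on which $L_j$ is constant. For a random pair of points, consider the probability that both lie in $Q$, on different $Q$-lines. We denote this probability by $\omega(Q)$ for two independent samples of $\nu$, by $\omega_B(Q)$ for two independent samples of $\pi_B$, and by $\omega_{ab}(Q)$ and $\omega_{bc}(Q)$ for the pairs $(a,b)$ and $(b,c)$. Since $F(b-a)\neq0$, we have $\omega_{ab}(Q)=\EE[\one_Q(a)\mu(Q)]$.

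In all four cases, both marginals are at most $2\nu$. Also, given either point, the other has the same value of $L_j$ with probability $O(\delta^3)$. This follows from \eqref{eq:NoCurve} for the independent pairs, and from Lemma \ref{le:Curves}(a) and \eqref{eq:SmallFiber} for $(b,c)$. By \eqref{eq:Additive}, the integral of the probability for a pair $(u,u')$ is the mean of $\sum_j(f_j(u)+f_j(u'))$, up to $O(\delta^3W)$.

If $f_j$ has a negative minimum $-m$, then \eqref{eq:Additive} gives $f_j\ge m$ outside one line. By \eqref{eq:NoCurve}, the negative part of $f_j$ has $\nu$-mean $O(\delta^3W)$. We conclude that
\begin{equation} \label{eq:Pairs}
\int\omega=2(W-1)+o(W),\quad\int\omega_{ab}=\int\omega+o(W),\quad\int\omega_{bc}=\int\omega_B+o(W).
\end{equation}
As $\omega_B\le4\omega$, all four integrals are $O(W)$.

Let $Q^-$ be obtained from $Q$ by deleting its $Q$-line of largest $\nu$-measure. Then
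\begin{equation} \label{eq:Trim}
\nu(Q)\nu(Q^-)\le\omega(Q)\le\nu(Q)^2.
\end{equation}
When $\nu(Q)\ge\delta$, this and \eqref{eq:NoCurve} give $\omega(Q)=(1-o(1))\nu(Q)^2$. Hence,
\begin{equation} \label{eq:FewLarge}
\int_{\nu\ge\eta}1=O(W/\eta^2)\qquad\text{for every }\eta\ge\delta.
\end{equation}

\parag{Cells that contain little of the fiber.}
Given $a$, a cell is \emph{relevant} if it contains $a$ or is outer. The aim of this step is to prove that, for every sequence $\theta=o(1)$,
\begin{equation} \label{eq:Light}
\int\EE\big[\mu(Q)\,\one[Q\text{ is relevant and }\mu(Q)<\theta]\big]=o(W).
\end{equation}

Set $s=\sum s_j$, $q=\sum q_j$, and $\zeta(a,b)=\sum_j\xi(L_j(a),L_j(b))$. Summing \eqref{eq:Local} over $j$ gives, whenever $F(b-a)\ne0$,
\begin{equation} \label{eq:Fiber}
s(a,b)-q(b)-\zeta(a,b)=-\log|F(b-a)|_v+q(a)-\sum_jt_j.
\end{equation}
In particular, the left side is constant on each fiber of $a$.

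We have $\langle\EE s(a,b)\rangle=\int\omega_{ab}=O(W)$, and we claim that also $\langle\EE q(b)\rangle=O(W)$. Fix $\tau$, $a$, and a fiber with $k\ge4p^2$. The outer cells with $\mu(Q)<1/(2p)$ lie in $p$ chains, so they cover less than half of $\Phi$. If $u\in\Phi$ is not covered, then $q(u)$ is at most the measure $Y$ of the cells with $\mu(Q)\ge1/(2p)$. By \eqref{eq:Fiber},
\[ q(b)\le Y+s(a,b)+|\zeta(a,b)|+|\zeta(a,u)|. \]
A cell with $\mu(Q)\ge1/(2p)$ contains $b$ and $c$ on different $Q$-lines with conditional probability at least $\mu(Q)(\mu(Q)-p/k)\ge1/(8p^2)$. Averaging over the uncovered points $u$, and then over everything else, gives
\[ \big\langle\EE\big[q(b)\one[k\ge4p^2]\big]\big\rangle\le8p^2\int\omega_{bc}+\int\omega_{ab}+O(1)=O(W). \]
By \eqref{eq:SmallFiber}, the fibers with $k<4p^2$ contribute an $O(\delta^3)$ fraction of $\langle\EE q(b)\rangle$. The claim follows.

Given $\tau,a,\Phi$, let $Z$ be the union of the relevant cells with $\mu(Q)<\theta$. These lie in $2p$ chains, so $\mu(Z)\le2p\theta$. Abbreviate $s=s(a,b)$ and $q=q(b)$. The left side of \eqref{eq:Light} is at most $\langle\EE[\one_Z(b)(s+q)]\rangle$, and $s+q=|s-q|+2\min\{s,q\}$. By \eqref{eq:Fiber},
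\[ |s-q|\le|\zeta(a,b)|+\EE_c\big[s(a,c)+q(c)+|\zeta(a,c)|\big]. \]
We apply Cauchy--Schwarz to the first term, which is supported on places of total weight one. This gives $\langle\EE[\one_Z(b)|s-q|]\rangle=O(\sqrt\theta+\theta W)=o(W)$.

To handle $\min\{s,q\}$, fix a constant $0<\beta<1/128$. We split the cells that contain $b$ into three classes:
\begin{enumerate}[noitemsep,topsep=1pt,label=(\roman*)]
\item $\nu(Q)\ge\beta^5$;
\item $\nu(Q)<\beta^5$ and $\Pr[a\in Q\mid b]<\beta$;
\item $\nu(Q)<\beta^5$ and $\Pr[a\in Q\mid b]\ge\beta$.
\end{enumerate}
If $a$ lies in a cell of class (ii), we bound $\min\{s,q\}$ by $q(b)$. These cells lie in $2p$ chains, so given $\tau$ and $b$ this happens with probability at most $2p\beta$. The contribution of this case is $O(\beta W)$. Otherwise, we bound $\min\{s,q\}$ by the measure of the cells of classes (i) and (iii). By \eqref{eq:FewLarge} and $\mu(Z)\le2p\theta$, class (i) contributes $O(\theta W/\beta^{10})=o(W)$.

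Class (iii) contributes at most $\int_{\nu<\beta^5}\pi_B(B_Q)$, where $B_Q$ is the set of $b\in B\cap Q$ with $\Pr[a\in Q\mid b]\ge\beta$. Set $x=\pi_A(Q^-)\le2\beta^5$ and $y=\pi_B(B_Q)$. By \eqref{eq:NoCurve}, every $b\in B_Q$ satisfies $\Pr[a\in Q^-\mid b]\ge\beta/2$. H\"older's inequality and \eqref{eq:Extremal} give
\[ (\beta y/2)^{1+\alpha}\le\big(\EE[\one_{Q^-}(a)\mu(B_Q)]\big)^{1+\alpha}\le x^\alpha\,\EE\big[\one_{Q^-}(a)\mu(B_Q)^{1+\alpha}\big]\le2xy. \]
Thus $y^\alpha\le8x/\beta^2\le\sqrt x$, so $y\le x^{1/(2\alpha)}=o(x^2)$. By \eqref{eq:Trim}, we have $x^2\le4\omega(Q)$, so class (iii) contributes $o(W)$. Since $\beta$ can be arbitrarily small, this proves \eqref{eq:Light}.

\parag{Fibers are equidistributed.}
Set $\omega^*(Q)=\EE[\one_Q(a)\mu(Q)^{1+\alpha}]$. If $\nu(Q)\ge\delta$, then \eqref{eq:Extremal} and $\pi_A(Q)\pi_B(Q)\le\nu(Q)^2$ give $\omega^*(Q)\le(1+o(1))\omega(Q)$.

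If $\nu(Q)<\delta$, then we claim that $\omega^*(Q)=o(\omega(Q))$. Let $\ell$ be the line deleted from $Q$, so that $\mu(Q)^{1+\alpha}\le2\mu(Q^-)^{1+\alpha}+2\mu(\ell)^{1+\alpha}$. By \eqref{eq:Extremal}, the first term contributes $O(\delta^\eps\nu(Q)\nu(Q^-))$, and $\delta^\eps=\alpha$. A fiber has at most $p$ points on $\ell$, and none if its center is on $\ell$. By \eqref{eq:Degree}, the second term contributes at most
\[ 2p\,|A\cap Q^-|\,|B\cap\ell|/T=O\big(\delta^3\nu(Q^-)\nu(Q)\big). \]
The claim now follows from \eqref{eq:Trim}.

When $\mu(Q)\ge\alpha$, we have $\mu(Q)\le\alpha^{-\alpha}\mu(Q)^{1+\alpha}$, and $\alpha^{-\alpha}\to1$. Combining the above with \eqref{eq:Light} for $\theta=\alpha$, we obtain, uniformly in $\eta\ge0$,
\begin{equation} \label{eq:EdgeUpper}
\int_{\nu\ge\eta}\omega_{ab}\le\int_{\nu\ge\max\{\eta,\delta\}}\omega+o(W).
\end{equation}
Taking $\eta=0$ and comparing with \eqref{eq:Pairs} shows that $\int_{\nu<\delta}\omega=o(W)$.

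The random variable $\mu(Q)$ has mean $\pi_B(Q)$ and second moment $\omega_{bc}(Q)+O(\delta^3)$. Hence $\Var\mu(Q)\le\omega_{bc}(Q)-\omega_B(Q)+O(\delta^3)$. By \eqref{eq:Pairs} and \eqref{eq:FewLarge},
\begin{equation} \label{eq:Variance}
\int_{\nu\ge\delta}\Var\mu(Q)+\int_{\nu<\delta}\omega_{bc}\le\int_{\nu<\delta}\omega_B+o(W)=o(W).
\end{equation}

\parag{Discarding the small cells.}
We now fix a sequence $\eta=o(1)$ that decreases so slowly that $\eta\ge\delta$, that $\kappa=o(\eta^2)$, and that the left side of \eqref{eq:Variance} is $o(\eta^2W)$. We claim that
\begin{equation} \label{eq:Small}
\int_{\nu<\eta}\omega_{ab}=o(W),\qquad\int_{\nu<\eta,\text{ outer}}\pi_B(Q)=o(W),\qquad\int_{\nu<\eta}\omega=o(W).
\end{equation}
The first two integrals are at most $\int_{\nu<\eta}\EE[\mu(Q)\one[Q\text{ is relevant}]]$. The event $\mu(Q)<4\eta$ contributes $o(W)$ to this, by \eqref{eq:Light}. By \eqref{eq:SmallFiber} and \eqref{eq:Additive}, the event $k<p/\eta$ contributes at most
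\[ \frac p\eta\Big\langle\EE\,\frac{s(a,b)+q(b)}k\Big\rangle=O(\delta^3W/\eta)=o(W). \]
It remains to consider the event that $\mu(Q)\ge4\eta$ and $k\ge p/\eta$. On this event $\mu(Q)(\mu(Q)-p/k)\ge\eta^2$, so its probability is at most $\omega_{bc}(Q)/\eta^2$. Since $\pi_B(Q)<2\eta$, its probability is also at most $\Var\mu(Q)/\eta^2$. By \eqref{eq:Variance}, it contributes $o(W)$. The third bound of \eqref{eq:Small} follows from the first, together with \eqref{eq:Pairs} and \eqref{eq:EdgeUpper}.

\parag{The ratios have small height.}
Set $\psi_Q(a)=\one_Q(a)-\one[Q\text{ is outer}]\in[-1,1]$, and
\[ R_v(a,b)=\int_{v,\,\nu\ge\eta}\psi_Q(a)\big(\one_Q(b)-\pi_B(Q)\big),\qquad S_v(a,b)=\int_{v,\,\nu<\eta}\psi_Q(a)\one_Q(b). \]
When $F(b-a)=0$, we instead set $S_v(a,b)=0$. Averaging \eqref{eq:Fiber} over the process at $v$ shows that, for some function $g_v$ and whenever $F(b-a)\neq0$,
\begin{equation} \label{eq:Decomp}
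-w_v\log|F(b-a)|_v=g_v(a)+R_v(a,b)+S_v(a,b).
\end{equation}
By \eqref{eq:Small}, both $\sum_v\EE|S_v|$ and $\sum_v\EE'|S_v|$ are $o(W)$. For the latter we use $\pi_A\times\pi_B\le4\,\nu\times\nu$.

Since $R_v+S_v$ is constant on fibers, $R_v(a,b)=\EE_cR_v(a,c)+\EE_cS_v(a,c)-S_v(a,b)$. By Cauchy--Schwarz, \eqref{eq:FewLarge}, and the choice of $\eta$,
\[ \sum_v\EE\big|\EE_cR_v(a,c)\big|\le\int_{\nu\ge\eta}\sqrt{\Var\mu(Q)}\le\sqrt{O(W/\eta^2)\cdot o(\eta^2W)}=o(W). \]
Thus $\sum_v\EE|R_v|=o(W)$. The function $R_v$ is an element of $\mathcal R$ multiplied by $\int_{v,\,\nu\ge\eta}1$. By \eqref{eq:Transfer} and \eqref{eq:FewLarge}, we get that $\sum_v\EE'|R_v|\le o(W)+O(\kappa W/\eta^2)=o(W)$.

Let $N$ and $G$ be as in Lemma \ref{le:Rigid}. From now on, $\EE$ refers to a new experiment. We choose $a_1,\ldots,a_N$ from $\pi_A$ and $b_1,\ldots,b_N$ from $\pi_B$, all independently. Let $\mathcal G$ be the event that $G\ne0$. Exposing the points one at a time and using \eqref{eq:NoCurve}, we see that $\mathcal G$ has probability $1-O(\delta^3)$. When we apply \eqref{eq:Decomp} to the numerator and denominator of $\rho_{il}$, the term $g_v(a_i)$ cancels. Therefore,
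\begin{equation} \label{eq:SmallHeight}
\EE\Big[\one_{\mathcal G}\sum_{i,l\le N}h(\rho_{il})\Big]=o(W).
\end{equation}

\parag{Reaching a contradiction.}
For $1\le i\le4$, choose $u_i\in\{a_i,b_i\}$ by a fair coin. These four points are independent samples of $\nu$. Set
\[ X=\int_{\nu\ge\eta}\one[u_1,u_2\in Q\text{ and }u_3,u_4\notin Q]. \]
Since $\nu(Q)\le1/2$, we get from \eqref{eq:Pairs} and \eqref{eq:Small} that $\EE X\ge\frac14\int_{\nu\ge\eta}\omega=(W-1)/2-o(W)$. We always have $X=O(W/\eta^2)$, so the complement of $\mathcal G$ contributes $o(W)$ to $\EE X$. Hence $\EE[\one_{\mathcal G}(1+X)]=\Omega(W)$.

Assume that $\mathcal G$ holds, fix $\tau$ and $j$, and consider at each level the number
\[ \Delta(t)=\one[u_1\sim u_2]+\one[u_3\sim u_4]-\one[u_1\sim u_3]-\one[u_2\sim u_4]. \]
A cell counted by $X$ comes from a part that meets $\{u_1,\ldots,u_4\}$ in exactly $\{u_1,u_2\}$ or exactly $\{u_3,u_4\}$. At a level that has such parts, their number is at most $\Delta(t)$. If there is even one such level, then $\Delta\ge0$ at every level, since the partitions are nested. The measure of the counted cells is therefore at most $|\int_\RR\Delta(t)\,dt|$. This integral equals $-\log|\chi_j|_v$ plus four terms $\pm\xi$. Summing over $j$ and over the places gives
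\[ X\le2\sum_jh(\chi_j)+O(1). \]
Lemma \ref{le:Rigid} and \eqref{eq:SmallHeight} now imply that $\EE[\one_{\mathcal G}(1+X)]=o(W)$. This contradiction completes the proof.
\end{proof}

It remains to pass from binary forms to distances.
\vspace{2mm}

\noindent {\bf Theorem \ref{th:Integer}.}
\emph{For every integer $p\ge2$ there exist $C,\alpha>0$ with the following property. Under the $\ell_p$ metric, every set $\pts$ of $n\ge2$ points in $\RR^2$ contains a point $u$ with $D(u,\pts)\ge ne^{-C\sqrt{\log n}}$. Moreover, for every $k\ge1$, at most $nk^{-\alpha}e^{C\sqrt{\log n}}$ points $u\in\pts$ satisfy $D(u,\pts)\le n/k$.}

\begin{proof}
We apply Theorem \ref{th:Forms} to both forms $F_\pm=x^p\pm y^p$, with a common $\alpha<1$. The $\ell_p$ circle of radius $r$ around $u$ is covered by the four level curves $F_+(z-u)=\pm r^p$ and $F_-(z-u)=\pm r^p$. One of these contains at least a quarter of the points of $\pts$ on the circle, and different radii lead to different level curves. Thus,
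\[ \sum_{u\in\pts}\ \sum_{r>0}\big|\{b\in\pts\ :\ \|b-u\|_p=r\}\big|^{1+\alpha}\le n^2e^{O(\sqrt{\log n})}. \]
By convexity, the inner sum is at least $(n-1)^{1+\alpha}D(u,\pts)^{-\alpha}$. When $D(u,\pts)\le n/k$, this is at least $nk^\alpha/4$, which proves the second assertion. The first follows by taking $k=e^{C'\sqrt{\log n}}$ with a large constant $C'$, and then increasing $C$.
\end{proof}

\section{$\ell_p$ metrics with irrational $p$} \label{sec:Generic}

This section is devoted to Theorem \ref{th:Generic}. Repeated distances generate a multiplicative group, and we estimate its rank from both sides in terms of a transcendence degree. We write $\td(S)$ for the transcendence degree of $\QQ(S)$ over $\QQ$.

\parag{Transcendence of powers.}
\emph{Schanuel's conjecture} states that $\td(z_1,\ldots,z_m,e^{z_1},\ldots,e^{z_m})\ge m$ whenever $z_1,\ldots,z_m\in\CC$ are linearly independent over $\QQ$. The following unconditional result is contained in Bays, Kirby, and Wilkie \cite[Theorem 1.1]{BKW10}. In it, $\mathcal E$ is the set of exponentially algebraic real numbers.

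\begin{theorem} \label{th:BKW}
There exists a countable set $\mathcal E\subset\RR$ such that, for every real $p\notin\mathcal E$ and all multiplicatively independent $z_1,\ldots,z_m>0$, we have $\td(z_1,\ldots,z_m,z_1^p,\ldots,z_m^p)\ge m$.
\end{theorem}

A \emph{relation} is a triple $(z_1,z_2,z_3)$ of positive numbers with
\[ 1+z_1^p-z_2^p-z_3^p=0\qquad\text{and}\qquad z_2,z_3\neq1. \]
Note that no nonempty proper subsum of these four terms vanishes.

\begin{lemma} \label{le:RankUpper}
Assume that $p\notin\mathcal E$, or that $p$ is irrational and Schanuel's conjecture holds. Let $\Gamma$ be the multiplicative group generated by the entries of finitely many relations. Then the rank of $\Gamma$ is at most $6\td(\Gamma)+6$.
\end{lemma}
\begin{proof}
Let $r$ be the rank of $\Gamma$, which is also the rank of $\Gamma^p=\{z^p:z\in\Gamma\}$. Set $d=\td(\Gamma)$ and $d'=\td(\Gamma^p)$. We first show that $d'\le2r/3$, by adding the relations one at a time.

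Suppose that a relation increases $r$ by $i\le3$. It then increases $d'$ by at most $i$. Assume that $i\ge1$ and that $d'$ increases by exactly $i$. Let $t_1,\ldots,t_i$ be a basis of the new group $\Gamma^p$ modulo the elements that have a positive power in the old one. Then $t_1,\ldots,t_i$ are algebraically independent over the old field $\QQ(\Gamma^p)$. Each of the four terms of the relation is a Laurent monomial in $t_1,\ldots,t_i$, with a coefficient that is algebraic over that field. The terms with a trivial monomial form a vanishing subsum that is nonempty and proper, which is impossible. Thus, when $i\ge1$, the increase in $d'$ is at most $i-1\le2i/3$.

If $p\notin\mathcal E$, then Theorem \ref{th:BKW} gives $d+d'\ge r$, so $r\le3d$. In the other case, let $V$ be the $\QQ$-span of $\log\Gamma$, and let $r'$ be the dimension of the $\QQ(p)$-span of $V$. Then $\td(V+pV)\le r'+1$. Since $p$ is irrational, $\dim_\QQ(V+pV)\ge2r'$. Applying Schanuel's conjecture to bases of $V$ and of $V+pV$ gives $d\ge r-r'-1$ and $d+d'\ge r'-1$. Adding these yields $2d+2\ge r-d'\ge r/3$.
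\end{proof}

\parag{Unit equations.}
We use the following special case of a theorem of Evertse, Schlickewei, and Schmidt \cite{ESS02}.

\begin{theorem} \label{th:ESS}
Let $\Gamma\subset\CC^*$ be a group of rank $r$. Then the equation $x_2+x_3-x_1=1$ has $O_r(1)$ solutions $x_1,x_2,x_3\in\Gamma$ in which no nonempty subsum of the left side vanishes.
\end{theorem}

\parag{Slopes.}
Consider $30$ points $a_i=(x_i,y_i)\in\RR^2$ with distinct $x$-coordinates and distinct $y$-coordinates. We call these points \emph{pins}. For distinct $i,j,l$, let $H_{ijl}$ be the curve
\[ (y-y_i)(x-x_j)=\lambda(x-x_i)(y-y_j), \]
where $\lambda\neq0$ is chosen so that the curve contains $a_l$.

\begin{lemma} \label{le:RankLower}
(a) The curve $H_{ijl}$ meets every $\ell_p$ circle around $a_i$ in at most eight points. \\[2mm]
(b) Let $M\subset\CC$ be an algebraically closed field that contains the coordinates of the pins. Let $(x,y)\in\RR^2\setminus M^2$ lie on no curve $H_{ijl}$ and on no axis-parallel line through a pin. Then the slopes $(y-y_i)/(x-x_i)$ generate a group of rank at least $13$ modulo $M^*$.
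\end{lemma}
\begin{proof}
(a) Move $a_i$ to the origin. Apart from the origin, the curve avoids the axes and is defined by $x_j/x-\lambda y_j/y=1-\lambda$. Parametrize an open quadrant of the circle $|x|^p+|y|^p=R$ by $t=|x|^p$. The left side of the equation becomes $c_1t^{-1/p}+c_2(R-t)^{-1/p}$, with $c_1c_2\neq0$. This function is strictly convex, strictly concave, or strictly monotone, so it attains each value at most twice.

(b) If $x\in M$, if $y\in M$, or if $x,y$ are algebraically independent over $M$, then the rank is $30$ by unique factorization. Otherwise, $M(x,y)$ is the function field of a smooth projective curve, on which $x$ and $y$ are non-constant. Let $X_i$ and $Y_i$ be the divisors of zeros of $x-x_i$ and $y-y_i$. Let $S$ be the space of vectors $(n_i)\in\QQ^{30}$ with $\sum n_iX_i=\sum n_iY_i$. The $X_i$ have disjoint supports, and so do the $Y_i$. Hence $S$ is defined by equations in at most two variables each, so it has a basis of vectors with disjoint supports.

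A basis vector supported on one index $i$ implies that $X_i=Y_i$. Suppose that this holds for three indices $i,j,l$. Then $(y-y_i)/(y-y_j)$ and $(x-x_i)/(x-x_j)$ have the same divisor, so their ratio is constant. Evaluating at a point of $X_l$ shows that this constant is $\lambda$, so $(x,y)\in H_{ijl}$, a contradiction. Therefore, $\dim S\le2+28/2=16$.

If a product of the slopes with exponents $n_i$ lies in $M^*$ and $\sum n_i=0$, then $(n_i)\in S$. The exponent vectors of all products that lie in $M^*$ thus span a space of dimension at most $17$. The rank is at least $30-17=13$.
\end{proof}

We now combine the two rank estimates.
\vspace{2mm}

\noindent {\bf Theorem \ref{th:Generic}.}
\emph{There exists an absolute constant $c>0$ for which the following holds. \\[2mm]
(a) For all but countably many real $p>1$, under the $\ell_p$ metric, every set $\pts$ of $n\ge2$ points in $\RR^2$ contains a point $u$ with $D(u,\pts)\ge cn$. \\[2mm]
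(b) If Schanuel's conjecture is true, then the same holds for every irrational $p>1$.}

\begin{proof}
Let $p>1$ be as in Lemma \ref{le:RankUpper}, and let $t$ be the largest value of $D(u,\pts)$. We show that $n=O(t)$. All constants in this proof are absolute.

Every line contains at most $t+1$ points of $\pts$. Thus, unless $n=O(t)$, we can greedily choose $30$ pins in $\pts$. We delete the points on axis-parallel lines through a pin, on lines through two pins, and on the curves $H_{ijl}$. By Lemma \ref{le:RankLower}(a), this deletes $O(t)$ points. Then, as long as some circle around a pin contains between one and eight of the remaining points, we delete those points. This deletes at most $240t$ more. Let $B$ be the set that remains. It suffices to prove that $|B|=O(1)$.

Consider a pin $a$ and a point $b\in B$. The circle around $a$ through $b$ contains at least nine points of $B$. At most eight vectors are obtained from $b-a$ by changing signs and swapping coordinates. So the circle contains a point $b'\in B$ for which $b'-a$ is not such a vector. Then
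\[ \left(\frac{|b_y-a_y|}{|b_x-a_x|},\ \frac{|b'_x-a_x|}{|b_x-a_x|},\ \frac{|b'_y-a_y|}{|b_x-a_x|}\right) \]
is a relation. Let $\Gamma$ be generated by the entries of these relations, over all $a$ and $b$, and let $r$ be its rank.

Let $M_0\subset\CC$ be the algebraic closure of the field generated by the coordinates of the pins. As long as there is a point $b_i\in B\setminus M_{i-1}^2$, we adjoin its coordinates to $M_{i-1}$ and take the algebraic closure $M_i$. If this process takes $J$ steps, then $\td(\Gamma)\le60+2J$. Up to sign, the slopes from the pins to $b_i$ lie in $\Gamma\cap M_i$. By Lemma \ref{le:RankLower}(b), they have rank at least $13$ modulo $M_{i-1}^*$. Together with Lemma \ref{le:RankUpper}, this gives
\[ 13J\le r\le6(60+2J)+6. \]
Hence $J\le366$ and $r=O(1)$.

Applying Theorem \ref{th:ESS} to $\Gamma^p$ shows that only $O(1)$ relations have entries in $\Gamma$. So the lines that join pins to points of $B$ have $O(1)$ distinct slopes. No point of $B$ is collinear with $a_1$ and $a_2$, so each is determined by its slopes to these two pins. We conclude that $|B|=O(1)$.
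\end{proof}

\end{document}
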